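# Checking the Partition Function of Ferromagnetic Two-spin Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether an approximation to the partition function of a ferromagnetic two-state spin system can be verified efficiently. Liu, Lu and Zhang showed that every such system other than the Ising model is #BIS-hard when its uniform external field is large. We prove that these hard problems have polynomial-time instance checkers: a program that claims to approximate the partition function can be made to prove its answer, using only further calls to itself. The same holds for #BIS, for every problem equivalent to it, and for the ferromagnetic Potts model. No checker is known for any counting problem that is NP-hard to approximate. Our tool is an interactive protocol for all positive log-supermodular weights, which uses convexity where the sum-check protocol uses low-degree polynomials. We do not decide whether #BIS has an FPRAS.

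## 1 Introduction

A two-state spin system on a graph $G=(V,E)$ has edge parameters $\beta,\gamma$ and an external field $\mu$, which we take to be positive rationals. Its partition function is
$$Z(G)=\sum_{\sigma\in\{0,1\}^V}\beta^{m_0(\sigma)}\gamma^{m_1(\sigma)}\mu^{n_0(\sigma)},$$
where $m_s(\sigma)$ counts the edges with both ends in state $s$, and $n_0(\sigma)$ counts the vertices in state $0$. The system is *ferromagnetic* if $\beta\gamma>1$. In that case we denote the problem of computing $Z(G)$ by Ferro$(\beta,\gamma,\mu)$.

A *randomized approximation scheme* receives an instance and an accuracy $\varepsilon$, and with probability at least $3/4$ returns the answer within a factor $e^{\pm\varepsilon}$. It is an FPRAS if its running time is polynomial in the instance size and $1/\varepsilon$. Counting problems are compared by the approximation-preserving reductions of [7], written $\le_{AP}$.

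Anti-ferromagnetic systems are tractable in the uniqueness region and NP-hard beyond it [19, 27]. Ferromagnetic systems behave differently. The Ising model $\beta=\gamma$ has an FPRAS for every uniform field [17]. For $\beta<\gamma$, Liu, Lu and Zhang [21] found a threshold $\mu_0(\beta,\gamma)$ such that Ferro$(\beta,\gamma,\mu)$ is equivalent to #BIS for all $\mu\ge\mu_0$. Here #BIS is the problem of counting independent sets in a bipartite graph. Algorithms for smaller fields appear in [9, 14, 15].

The meaning of this hardness result depends on the status of #BIS. It has been conjectured to be of intermediate complexity, with no FPRAS and yet not NP-hard to approximate [7]. Liu and Yin [22] recently approximated it on $N$-vertex graphs in time $\exp(\widetilde O(N^{1/3}))$.

Another candidate for intermediate complexity, graph isomorphism, has an *instance checker* [3]. Whether SAT has one is a long-standing open question [3, 24]. We study this property for approximate counting.

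A *program* for a counting problem is an arbitrary randomized procedure that maps an instance and an accuracy to a number, independently on each call. It is *correct* if it is a randomized approximation scheme. A *checker* receives an instance $x$, parameters $\varepsilon,\delta$, and oracle access to a program. It runs in time $\mathrm{poly}(|x|,1/\varepsilon,\log(1/\delta))$ and requests only accuracies that are inverse polynomial in $|x|/\varepsilon$. It outputs a number or "fail", subject to two conditions.

- For every program, the probability of outputting a number that is not within a factor $e^{\pm\varepsilon}$ of the answer is at most $\delta$.
- For a correct program, the probability of "fail" is at most $\delta$.

The difficulty lies in upper bounds. A program may ignore an entire phase of the system, and then no sample it produces need reveal the omission. The sum-check protocol [23] excludes this, but its prover must count exactly. Our main result is that, for ferromagnetic systems, an approximate prover suffices.

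**Theorem 1.** *The following problems have checkers.*

1. *#BIS, and every problem equivalent to it under $\le_{AP}$. This includes* Ferro$(\beta,\gamma,\mu)$ *for $\beta<\gamma$, $\beta\gamma>1$ and $\mu\ge\mu_0(\beta,\gamma)$.*
2. *The random-cluster partition function of a multigraph, for any fixed rationals $q\ge1$ and edge weight $u>0$. This includes the ferromagnetic Potts model.*

Part 1 also covers downsets of partial orders [7], stable matchings [5], and the Ising model with local fields [11]. The Potts model with $q\ge3$ is #BIS-hard [12], but is not known to be #BIS-easy.

The theorem bears on both halves of the conjecture about #BIS.

**Corollary 2.**

1. *If approximating #BIS is NP-hard under randomized reductions, then SAT has an instance checker.*
2. *If #BIS can be approximated by circuits of size $\mathrm{poly}(N,1/\varepsilon)$, then deciding whether a bipartite graph has at least $2T$ or at most $T$ independent sets is in promise $\mathrm{MA}\cap\mathrm{coMA}$.*
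3. *One explicit approximation scheme for #BIS is as fast as any other, up to a polynomial. In particular, it is an FPRAS if any FPRAS exists.*

The underlying protocol does not use the graph. Write $[k]=\{1,\dots,k\}$. A weight $W:2^{[n]}\to\mathbb R_{>0}$ is *log-supermodular* if
$$W(S\cup T)\,W(S\cap T)\ge W(S)\,W(T)\qquad\text{for all }S,T.$$
Every ferromagnetic two-spin system has such a weight. For $S\subseteq[k]$ define
$$F_k(S)=\ln\sum_{T\subseteq[n]\setminus[k]}W(S\cup T),$$
so that $F_n=\ln W$ and $F_0(\emptyset)=\ln Z$, where $Z=\sum_SW(S)$. Throughout, $n\ge1$, $0<\varepsilon\le1$, and $B\ge1$ is a known integer with $|\ln W|\le B$.

**Theorem 3.** *There is an interactive protocol whose verifier has oracle access to a log-supermodular $W$, runs in time $\mathrm{poly}(n,B,1/\varepsilon,\log(1/\delta))$, and either rejects or outputs a number $z$. It has the following properties.*

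1. *A polynomial-time prover that can obtain the values $F_k(S)$ to additive error $\varepsilon/(120n^2)$ is never rejected.*
2. *For every prover, the probability that the verifier outputs a $z$ with $|z-\ln Z|>\varepsilon$ is at most $\delta$.*

The prover's claim is a linear upper bound on $F_k$, specified by its values along a chain of subsets of $[k]$. In each round the verifier inserts the next variable at a random position of the chain. The distribution of that position is read off from a polygon inscribed in the graph of $\ln(1+e^t)$. By convexity, a false upper bound stays false in expectation. After $n$ rounds, supermodularity lets the verifier test the bound on all $2^n$ sets with only $n+1$ evaluations of $W$.

The protocol also gives a black-box algorithm that needs no prover.

**Theorem 4.** *Let $\mathcal W$ be a known finite family of log-supermodular weights on $[n]$ with $|\ln W|\le B$. For an unknown $W\in\mathcal W$, one can find $\ln Z$ to additive error $\varepsilon$, with probability at least $1-\delta$, using $\mathrm{poly}(n,B,1/\varepsilon,\log(1/\delta),\log|\mathcal W|)$ queries to $W$.*

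Thus no family of weights with polynomial-size descriptions can yield a superpolynomial query lower bound for log-supermodular counting. Theorem 4 bounds queries only, not time.

Our results stop short of the central question in this area. We neither construct nor exclude an FPRAS for #BIS, and we do not improve the running time of [22]. What we show is that any approximation algorithm for #BIS, including an unanalyzed heuristic, can be made to certify its answers at polynomial cost.

### 1.1 Related works

The closest work is that of Liu and Yin [22]. They express $\ln Z$ as the maximum of a concave functional of sequential decision rules, using an identity equivalent to one of Hazan and Jaakkola [16]. Every decision rule then gives a lower bound. Our protocol can be viewed as an exact dual of their principle. The idea of bounding a sequential optimum by martingale corrections comes from stochastic control [4, 25].

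Linear bounds from chains go back to Edmonds [8]. They underlie the upper bounds on log-supermodular partition functions in [6, 26], which are not tight in general.

Lower bounds on the size of a set can be verified for arbitrary problems [13]. Upper bounds cannot be verified by black-box methods in general [10], and the sum-check protocol gets around this by arithmetization. The applications of checkers in Corollary 2 follow standard arguments [2, 3, 18]. Theorem 4 combines our protocol with Littlestone's halving method [20].

## 2 The Protocol

The prover first announces a value $z\in[-B,B+n]$, an interval that contains $\ln Z$. The verifier then runs two tests. The *chain test* detects a value that is too small, and the *path test* detects one that is too large. We describe both in exact arithmetic and treat precision in Section 2.4. Put
$$\tau=\frac{\varepsilon}{6n},\qquad \ell(t)=\ln(1+e^t).$$
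The function $\ell$ is convex, with $0<\ell'<1$ and $\ell(-t)=\ell(t)-t$.

### 2.1 Log-supermodular Weights and Chains

Fix $0\le k<n$, let $v=k+1$, and write $S+v$ for $S\cup\{v\}$. For $S\subseteq[k]$ let
$$D_k(S)=F_{k+1}(S+v)-F_{k+1}(S).$$
Since $e^{F_k(S)}=e^{F_{k+1}(S)}+e^{F_{k+1}(S+v)}$, we have
$$F_{k+1}(S)=F_k(S)-\ell(D_k(S)),\qquad F_{k+1}(S+v)=F_k(S)-\ell(-D_k(S)).\tag{1}$$

**Lemma 5.** *We have $|D_k(S)|\le2B$, and $D_k(S)\le D_k(S')$ whenever $S\subseteq S'$.*

*Proof.* The bound holds because any two values of $W$ have ratio at most $e^{2B}$.

For monotonicity we use the four functions theorem [1]. It states that if nonnegative set functions satisfy $f_1(T)f_2(T')\le f_3(T\cup T')f_4(T\cap T')$ for all $T,T'$, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$. For $T\subseteq[n]\setminus[k+1]$, let $f_1(T),\dots,f_4(T)$ be the values of $W$ on the union of $T$ with $S+v$, $S'$, $S'+v$ and $S$, respectively. The hypothesis is log-supermodularity, and the conclusion is $D_k(S)\le D_k(S')$. ∎

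A *labelled chain* on $[k]$ is a chain
$$\emptyset=S_0\subset S_1\subset\dots\subset S_k=[k],\qquad S_j=S_{j-1}+e_j,$$
together with real labels $c_0,\dots,c_k$. The label $c_j$ is the claimed value of $F_k(S_j)$. The labels extend to a linear function on all subsets of $[k]$:
$$U(S)=c_0+\sum_{j:\,e_j\in S}(c_j-c_{j-1}).$$
The *deficit* of the labelled chain is
$$\Delta=\max_{S\subseteq[k]}\bigl(F_k(S)-U(S)\bigr).$$
The verifier never computes the deficit. At the last level, however, it is controlled by the labels alone.

**Lemma 6.** *For a labelled chain on $[n]$, let $M=\max_j|c_j-\ln W(S_j)|$. Then $\Delta\le3nM$.*

*Proof.* Write $\varphi=\ln W$. For every $S$, supermodularity gives
$$\varphi(S)-\varphi(\emptyset)=\sum_{j:\,e_j\in S}\bigl(\varphi(S\cap S_j)-\varphi(S\cap S_{j-1})\bigr)\le\sum_{j:\,e_j\in S}\bigl(\varphi(S_j)-\varphi(S_{j-1})\bigr).$$
So the deficit is at most $0$ when the labels are exact. Replacing exact labels by the $c_j$ changes $U(S)$ by at most $(2n+1)M\le3nM$. ∎

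### 2.2 The Chain Test

> **Chain test.** Start with the chain $S_0=\emptyset$ and the label $c_0=z$. For $k=0,\dots,n-1$, with $v=k+1$, do the following.
>
> 1. The prover sends numbers $-2B\le d_0\le\dots\le d_k\le2B$, claimed to be $D_k(S_0),\dots,D_k(S_k)$. The verifier rejects a message not of this form.
> 2. The verifier draws and announces $J\in\{0,\dots,k\}$, distributed so that for $1\le j\le k$,
> $$\Pr[J<j]=a_j:=\int_0^1\ell'\bigl(d_{j-1}+s(d_j-d_{j-1})\bigr)\,ds.$$
> 3. The new chain is $S_0,\dots,S_J,\ S_J+v,\dots,S_k+v$. A set $S_j$ in it gets the label $c_j-\ell(d_j)$. A set $S_j+v$ in it gets the label $c_j-\ell(-d_j)$.
>
> Finally, the verifier evaluates $W$ on the $n+1$ sets of the chain. It accepts if every label is within $\tau$ of the corresponding value of $\ln W$.

Since $\ell'$ is increasing and the $d_j$ are sorted, we have $0<a_1\le\dots\le a_k<1$. So step 2 defines a distribution. Moreover,
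$$a_j(d_j-d_{j-1})=\ell(d_j)-\ell(d_{j-1}).\tag{2}$$
This identity is used twice, first in the following convexity estimate. We write $x_+=\max(x,0)$.

**Lemma 7.** *For every real $t$, we have $\mathbb E\,(t-d_J)_+\ge\ell(t)-\ell(d_0)$.*

*Proof.* The function $h(t)=\mathbb E(t-d_J)_+$ is continuous and piecewise linear. It vanishes for $t\le d_0$, where the right-hand side is at most $0$.

On a nonempty interval $(d_{j-1},d_j)$ its slope is $\Pr[d_J<t]=\Pr[J<j]=a_j$. By (2), $h(d_j)=\ell(d_j)-\ell(d_0)$ for every $j$. On $[d_0,d_k]$, therefore, $h$ is the chord interpolation of the convex function $\ell-\ell(d_0)$, and lies above it.

For $t>d_k$ the slope of $h$ is $1$, which exceeds $\ell'(t)$. ∎

The next lemma is the key step. It holds for every positive weight and every well-formed message.

**Lemma 8.** *Let $\Delta$ and $\Delta'$ be the deficits before and after a round. Conditioned on the history up to and including the prover's message, $\mathbb E\,\Delta'\ge\Delta$.*

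*Proof.* Let $U$ and $U'$ be the old and new linear functions. We first compute the coefficients of $U'$.

- Its constant term is $c_0-\ell(d_0)$.
- The coefficient of $v$ is $\ell(d_J)-\ell(-d_J)=d_J$.
- The element $e_j$ precedes $v$ in the new chain if $j\le J$, and follows it otherwise. Its coefficient is therefore
$$(c_j-c_{j-1})-\bigl(\ell(d_j)-\ell(d_{j-1})\bigr)+\mathbf 1[J<j]\,(d_j-d_{j-1}).$$

By (2), the last expression has expectation $c_j-c_{j-1}$. Hence, for every fixed $S\subseteq[k]$,
$$\mathbb E\,U'(S)=U(S)-\ell(d_0),\qquad U'(S+v)=U'(S)+d_J.\tag{3}$$

Now let $S$ attain the maximum defining $\Delta$, and put $t=D_k(S)$. This choice does not depend on $J$. Considering only the two sets $S$ and $S+v$ in the definition of $\Delta'$ gives
$$\Delta'\ge F_{k+1}(S)-U'(S)+(t-d_J)_+.$$
Taking expectations and applying (1), (3) and Lemma 7, we obtain
$$\mathbb E\,\Delta'\ge\bigl(F_k(S)-\ell(t)\bigr)-\bigl(U(S)-\ell(d_0)\bigr)+\bigl(\ell(t)-\ell(d_0)\bigr)=\Delta.\qquad∎$$

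**Lemma 9.** *If $z<\ln Z-\varepsilon$, the chain test rejects with probability at least $\varepsilon/(36n^2B)$, whatever the prover does.*

*Proof.* We may assume that all messages are well formed, since a malformed one causes rejection. The initial deficit is $\ln Z-z>\varepsilon$. By Lemma 8, the final deficit has expectation greater than $\varepsilon$.

We have $|z|\le2nB$, and each round changes a label by at most $\ell(2B)\le3B$. The quantity $M$ of Lemma 6 is therefore always at most $6nB$. The test rejects exactly when $M>\tau$. If this has probability $p$, then Lemma 6 gives
$$\varepsilon<3n\,\mathbb E M\le3n(\tau+6nBp)=\varepsilon/2+18n^2Bp.\qquad∎$$

### 2.3 The Path Test

The other direction is ordinary importance sampling.

> **Path test.** Start with $S=\emptyset$ and the label $c=z$. For $k=0,\dots,n-1$, with $v=k+1$, the prover sends $d\in[-2B,2B]$, claimed to be $D_k(S)$. With probability $e^d/(1+e^d)$, the verifier replaces $(S,c)$ by $(S+v,\ c-\ell(-d))$. Otherwise it replaces $(S,c)$ by $(S,\ c-\ell(d))$. It announces its choice. At the end it accepts if all messages were in range and $|c-\ln W(S)|\le\tau$.

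**Lemma 10.** *If $z>\ln Z+\varepsilon$, the path test rejects with probability at least $\varepsilon/4$, whatever the prover does.*

*Proof.* Again we may assume that all messages are in range. The two outcomes of a round have probabilities $e^{-\ell(-d)}$ and $e^{-\ell(d)}$. So the conditional expectation of $e^{F_{k+1}(S')-c'}$, for the new pair $(S',c')$, is
$$e^{F_{k+1}(S+v)-c}+e^{F_{k+1}(S)-c}=e^{F_k(S)-c}.$$
It follows that at the end $\mathbb E[W(S)e^{-c}]=Ze^{-z}<e^{-\varepsilon}$. Acceptance requires $W(S)e^{-c}\ge e^{-\tau}$. By Markov's inequality, this has probability at most $e^{\tau-\varepsilon}\le e^{-\varepsilon/2}\le1-\varepsilon/4$. ∎

### 2.4 Proof of Theorem 3

Let $\eta=\varepsilon/(120n^2)$. We require every number sent by the prover to be an integer multiple of a fixed power of two in $(\eta/2,\eta]$.

**Lemma 11.** *Given the values $F_k(S)$ to additive error $\eta$, a polynomial-time prover can send well-formed messages so that, in both tests, every final label is within $\tau/4$ of the corresponding value of $\ln W$.*

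*Proof.* The prover rounds its estimate of $\ln Z$ and clips it to $[-B,B+n]$. The resulting $z$ has error at most $2\eta$.

It estimates each required value $D_k(S)$ as a difference of two values of $F_{k+1}$, rounds it, and clips it to $[-2B,2B]$. The error is at most $3\eta$. In the chain test it sends the running maxima of these estimates. By Lemma 5 the true values are nondecreasing along the chain, so the errors remain at most $3\eta$.

The label updates are the identities (1) with $d$ in place of $D_k$, and $\ell$ is $1$-Lipschitz. Each round therefore adds at most $3\eta$ to the error of a label. The final error is at most $2\eta+3n\eta\le5n\eta=\tau/4$. ∎

We now make the verifier finite.

- It computes each final label error to within $\tau/4$, and rejects if the computed value exceeds $3\tau/4$. Thus an error greater than $\tau$ is always rejected, and an error of at most $\tau/2$ never is.
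- It makes each random choice with total variation error at most $\varepsilon/(72n^3B)$.

Both take polynomial time. For the second, note that $a_j$ is Lipschitz in $d_{j-1}$ and $d_j$.

After receiving $z$, the verifier runs each test
$$R=\lceil72n^2B\varepsilon^{-1}\ln(1/\delta)\rceil$$
times in sequence. It outputs $z$ if all runs accept. Part 1 of the theorem follows from Lemma 11.

For part 2, suppose that $|z-\ln Z|>\varepsilon$. By Lemma 9 or Lemma 10, one of the two exact tests rejects with probability at least $\varepsilon/(36n^2B)$. The $n$ inexact random choices reduce this by at most $\varepsilon/(72n^2B)$. The bound holds conditionally on all earlier runs. Hence all runs accept with probability at most
$$\bigl(1-\varepsilon/(72n^2B)\bigr)^R\le\delta.\qquad∎$$

## 3 Instance Checkers

To obtain a checker from Theorem 3, we let the program play the prover. This works whenever the sums $e^{F_k(S)}$ are instances of the original problem.

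### 3.1 Proof of Theorem 1

**Bipartite independent sets.** Let $G$ have $N$ vertices, with sides $[n]$ and $Y$. The case $n=0$ is trivial. Let $\Gamma(S)\subseteq Y$ be the neighbourhood of $S\subseteq[n]$, and put
$$W(S)=2^{|Y\setminus\Gamma(S)|}.$$
Then $Z$ is the number of independent sets of $G$. Since $|\Gamma(S)|$ is submodular, $W$ is log-supermodular, and we may take $B=N$. The value $e^{F_k(S)}$ is the number of independent sets in the bipartite graph obtained by deleting $[k]\cup\Gamma(S)$.

The checker simulates both parties of Theorem 3, with accuracy $\varepsilon/2$. To estimate $F_k(S)$, it takes the median of logarithmically many calls to the program on this smaller graph. If the verifier outputs $z$, the checker outputs a rational approximation of $e^z$. Otherwise it outputs "fail".

Soundness for every program is part 2 of Theorem 3. If the program is correct, then with probability at least $1-\delta$ all medians are accurate, and part 1 applies. Note that the checker calls the program only on graphs with at most $N$ vertices, at an accuracy $\Omega(\varepsilon/N^2)$.

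**The random-cluster model.** Let the edge set of a multigraph, with loops allowed, be $[n]$. Put
$$W(S)=q^{\kappa(S)}u^{|S|},$$
where $\kappa(S)$ is the number of connected components of the spanning subgraph with edge set $S$. The rank function of the graphic matroid is submodular, so $\kappa$ is supermodular and $W$ is log-supermodular for $q\ge1$. The bound $B$ is linear in the size of the graph.

The value $e^{F_k(S)}$ is $u^{|S|}$ times the partition function of the multigraph obtained by contracting $S$ and deleting $[k]\setminus S$. So the same construction applies. For integer $q$ this partition function is that of the ferromagnetic Potts model.

**Equivalent problems.** The rest of Theorem 1 follows from [21] and the next lemma.

**Lemma 12.** *If $A\le_{AP}A'\le_{AP}A$ and $A'$ has a checker, then so does $A$.*

*Proof.* Let $P$ be a program for $A$. Running the reduction from $A'$ to $A$ with the oracle $P$ gives a program $P'$ for $A'$, which is correct if $P$ is.

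Now run the reduction from $A$ to $A'$, amplified to error probability $\delta/2$. Answer each of its at most $Q$ queries by the checker for $A'$, applied to $P'$ with error parameter $\delta/(2Q)$. Output "fail" as soon as that checker does. If $P$ is correct, this happens with probability at most $\delta/2$.

For an arbitrary $P$, compare this run with one in which every failed or inaccurate answer is replaced by an accurate one. The latter run uses a valid oracle, so it errs with probability at most $\delta/2$. The actual run either aborts or agrees with it, unless the checker returns an inaccurate number. That has probability at most $\delta/2$. ∎

### 3.2 Proof of Corollary 2

*Part 1.* By Stockmeyer's theorem [28], #BIS can be approximated in randomized polynomial time with an oracle for SAT. So a program for SAT yields a program for #BIS that is correct whenever the former is. Run the assumed reduction from SAT to #BIS, and answer its queries by the checker of Theorem 1 applied to this program. The argument of Lemma 12 shows that this is an instance checker for SAT.

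*Part 2.* Merlin sends circuits for all graphs with at most $N$ vertices, at the accuracy that the checker requests when $\varepsilon=1/4$. Arthur runs the checker with these circuits as the program, and rejects if it fails. Otherwise he compares its output with $\sqrt2\,T$. Since $e^{1/4}<\sqrt2$, either answer to the promise problem can be certified in this way.

*Part 3.* Let $P_1,P_2,\dots$ enumerate the randomized machines. In stage $r=1,2,\dots$, for each $i\le r$, run the checker with error parameter $\delta4^{-r}$ on the program "$P_i$, stopped after $2^r$ steps". Output the first number obtained. It is inaccurate with probability at most $\sum_r r4^{-r}\delta=4\delta/9$.

Suppose that $P_i$ is correct and takes at most $t$ steps on graphs with at most $N$ vertices, at the accuracy requested. Then stage $r=\max(i,\lceil\log_2t\rceil)$ produces a number with probability at least $1-\delta/4$. The time spent up to that stage is polynomial in $2^i$, $t$, $N$, $1/\varepsilon$ and $\log(1/\delta)$. ∎

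## 4 Black-box Weights

We now remove the prover at the price of unbounded computation. The point is that an average of supermodular functions is supermodular. So the average of the remaining candidates can always serve as an honest prover.

*Proof of Theorem 4.* Maintain a set $\mathcal V\subseteq\mathcal W$ containing $W$, initially all of $\mathcal W$. In each phase, let
$$\bar\varphi=\frac1{|\mathcal V|}\sum_{W'\in\mathcal V}\ln W'.$$
The weight $e^{\bar\varphi}$ is log-supermodular, and $|\bar\varphi|\le B$. Its restricted sums can be computed without any query.

Run the protocol with the prover of Lemma 11 for the weight $e^{\bar\varphi}$, but let the verifier query the true weight $W$. If the verifier outputs $z$, return it.

Otherwise, some queried set $S$ has a label more than $\tau/2$ away from $\ln W(S)$. By Lemma 11, that label is within $\tau/4$ of $\bar\varphi(S)$. Hence
$$|\bar\varphi(S)-\ln W(S)|>\tau/4.$$
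Delete from $\mathcal V$ all members whose value at $S$ differs from $W(S)$. If these form a fraction $\rho$ of $\mathcal V$, then $|\bar\varphi(S)-\ln W(S)|\le2B\rho$. Therefore
$$\rho>\frac{\tau}{8B}=\frac{\varepsilon}{48nB}.$$

Since $W$ is never deleted, there are at most $K=1+48nB\varepsilon^{-1}\ln|\mathcal W|$ phases. Run each with error parameter $\delta/K$. Part 2 of Theorem 3 holds for every prover, so the returned value is accurate with probability at least $1-\delta$. Each phase makes $O\bigl(n^3B\varepsilon^{-1}\ln(2K/\delta)\bigr)$ queries. ∎

Neither Theorem 3 nor Theorem 4 holds for general positive weights. Let $W_0\equiv1$, and let $W_S$ agree with $W_0$ except that $W_S(S)=2^{n+2}$. These $2^n+1$ weights satisfy $|\ln W|\le n+2$, and $Z(W_S)>4Z(W_0)$.

Consider a verifier or an algorithm that makes $Q$ queries on $W_0$. Some set $S$ is queried with probability at most $Q/2^n$. With the remaining probability, the execution on $W_S$, using the same prover, is identical. For $\varepsilon=1/4$ and $\delta=1/4$, this forces $Q=\Omega(2^n)$.
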